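\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\FAut}{\mathrm{FAut}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Yes}{\mathsf{Yes}}
\newcommand{\No}{\mathsf{No}}

\begin{document}

\title[Undecidability at linear activity]{Conjugacy, order and transitivity are undecidable in contracting groups of linear activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every alphabet with at least two letters we construct a contracting automaton group of linear activity whose conjugacy and order problems are unsolvable. It embeds in no finitely generated group with solvable conjugacy problem. This answers the question of \v Suni\'c and Ventura for contracting groups and for Sidki's classes $\Pol(k)$, $k\ge1$, and a question of Bartholdi and Mitrofanov. It also shows that conjugacy is undecidable in the group of all finite-state automorphisms. On three or more letters, level transitivity of a finite-state automorphism is undecidable. The groups can be made regular branch, whereas regular branch automaton groups of bounded activity are shown to have solvable conjugacy problem.
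\end{abstract}

\maketitle

\section{Introduction}

An \emph{automaton group} is a group of automorphisms of a regular rooted tree $X^*$ generated by a finite set that is closed under taking sections. The basic decision problems for these groups, and for the group $\FAut(X^*)$ of all finite-state automorphisms, were raised by Grigorchuk, Nekrashevych and Sushchanski\u\i\ \cite{GNS}.

\v Suni\'c and Ventura \cite{SV} constructed automaton groups with unsolvable conjugacy problem. Their groups contain free subgroups, so they lie outside the two classes that contain most of the important examples: contracting groups \cite{Ne}, and Sidki's groups $\Pol(k)$ of automata whose activity grows polynomially with degree at most $k$ \cite{Si}. They asked \cite[Question 1.2]{SV} whether the conjugacy problem is solvable
\begin{itemize}
\item[(i)] in all finitely generated contracting self-similar groups;
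\item[(ii)] in the automaton groups contained in $\Pol(k)$, for $k\ge0$.
\end{itemize}

\subsection*{Previous results}
The conjugacy problem is solvable in the Grigorchuk group and in several related families of branch groups \cite{Le,Ro,WZ,GW}. Bondarenko, Bondarenko, Sidki and Zapata \cite{BBSZ} treated \emph{bounded} automorphisms, the elements of $\Pol(0)$. Their orders are computable, and their conjugacy in each of $\Pol(0)$, $\FAut(X^*)$ and $\Aut(X^*)$ is decidable. See \cite{Ba} for recent decidability results on bounded actions. The conjugacy problem for the whole group $\FAut(X^*)$ is listed as open in \cite{BBSZ}. It is not settled by \cite{SV}, where conjugators are confined to a subgroup. Steinberg \cite{St} gave a partial answer to the question whether level transitivity of a finite-state automorphism is decidable. His algorithm works in iterated wreath products of cyclic groups, and in particular on the binary tree.

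On the negative side, Gillibert \cite{Gi} and Bartholdi and Mitrofanov \cite{BM} proved that the order problem for automaton groups is undecidable, the latter even for contracting groups. These results do not cover polynomial activity. The cases of linear and polynomial activity are posed in \cite[\S4]{BM}; see also \cite{BGKP}. Bishop and Schesler \cite{BS} recently constructed finitely generated branch groups with solvable word problem and unsolvable conjugacy problem.

\subsection*{New results}
Fix disjoint recursively enumerable sets $\Yes,\No\subseteq\mathbb N$ that are \emph{recursively inseparable}: no recursive set contains one and misses the other.

\begin{mainthm}\label{A}
On every alphabet with $d\ge2$ letters there are a contracting automaton group $G\le\Pol(1)$ and computable sequences $f_n,g_n$ of words in its generators such that every $f_n$ has infinite order and
\begin{itemize}
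\item if $n\in\Yes$, then $g_n$ is conjugate to $f_n$ in $G$;
\item if $n\in\No$, then $g_n$ has finite order.
\end{itemize}
Hence the conjugacy and order problems of $G$ are unsolvable, and every finitely generated group containing $G$ has unsolvable conjugacy problem.

On an alphabet with $d^m$ letters, for a suitable $m$, there is such a group that is also self-replicating and regular branch.
\end{mainthm}

So the answer to (i) is no, and the answer to (ii) is no for every $k\ge1$. The groups are amenable by \cite{AAV}, and their word problem is solvable in polynomial time \cite[Proposition 2.13.10]{Ne}.

\begin{mainthm}\label{B}
On every alphabet with $d\ge3$ letters there is a contracting automaton group $G\le\Pol(1)$ for which no algorithm decides whether a given element acts transitively on every level.
\end{mainthm}

Equivalently, one cannot decide whether an element is ergodic on the boundary of the tree, or whether it is conjugate in $\Aut(X^*)$ to the adding machine. The bound $d\ge3$ is optimal by \cite{St}, and $\Pol(1)$ cannot be replaced by $\Pol(0)$, by \cite{BBSZ}.

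\begin{maincor}\label{C}
\leavevmode
\begin{enumerate}
\item Let $|X|\ge2$, and let $\Gamma$ be $\Pol(k)$ with $k\ge1$, or $\FAut(X^*)$, or $\Aut(X^*)$. It is undecidable whether two given automata in $\Pol(1)$ are conjugate in $\Gamma$.
\item The isomorphism problem for contracting automaton groups of linear activity is undecidable.
\item It is undecidable whether a given automaton of at most quadratic activity generates a contracting group.
\end{enumerate}
\end{maincor}

Without the bounds on activity, statements like (2) and (3) can be derived from \cite{BM} by the argument we use. Our last result shows that, among regular branch groups, the degree of activity in Theorem~\ref{A} is optimal.

\begin{mainthm}\label{D}
Let $G\le\Aut(X^*)$ be a contracting automaton group with a normal subgroup $K$ such that $K^X\le K$ and $G/K$ is virtually polycyclic. If $G\le\Pol(0)$, or if $G$ is a torsion group, then $G$ has solvable conjugacy problem. In particular, every regular branch automaton group in $\Pol(0)$ has solvable conjugacy problem.
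\end{mainthm}

One case of the question of \v Suni\'c and Ventura is not settled here: $k=0$ without a branching hypothesis.

\subsection*{The method}
As in \cite{Gi,BM}, a step of a computation is performed by raising an element to the length of one of its cycles and taking a section. In \cite{BM} a counter with value $n$ is stored as $x^{2^n}$. It is incremented by duplicating the state $x$, and this forces exponential activity.

We store counters as powers of a single adding machine, which is never duplicated. Such a power can be cut into pieces, and the pieces can be moved and reassembled, but only residues of its exponent can be observed. Section~\ref{s:machines} shows that these operations still allow a zero test. Section~\ref{s:automaton} realizes them on the tree. Linear activity is needed only to create a bounded number of new units at each step.

Our other ingredients are classical. These are the commutator trick for branching, the use of orders to obstruct conjugacy in all overgroups (which goes back to Macintyre; see \cite{Da}), and, for Theorem~\ref{D}, the coset method of \cite{Le,Ro,GW} and the orbit-signalizers of \cite{BBSZ}.

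\section{Preliminaries}\label{s:prelim}

Groups act on the right. The \emph{section} $g|_u$ of $g\in\Aut(X^*)$ at $u\in X^*$ is defined by $(uw)^g=u^g\,w^{g|_u}$, so that $(fg)|_u=f|_u\,g|_{u^f}$. An automorphism is determined by its \emph{root permutation} of $X$ and its sections at the letters. We identify a permutation of $X$ with the automorphism having that root permutation and trivial sections at all letters.

An automorphism $g$ is \emph{finite-state} if it has finitely many sections. It lies in $\Pol(k)$ if, moreover, the number of $u\in X^n$ with $g|_u\ne1$ is $O(n^k)$. A set is \emph{self-similar} if it contains all sections of its elements. A self-similar group $G$ is \emph{contracting} if there is a finite set $\mathcal N\subseteq G$ such that each $g\in G$ has $g|_u\in\mathcal N$ for all sufficiently long $u$.

Write $u*g$ for the automorphism that acts as $g$ below the vertex $u$ and trivially elsewhere. For a group $K$ put $K^X=\prod_{x\in X}x*K$. A self-similar group $G$ is \emph{self-replicating} if it is transitive on $X$ and $g\mapsto g|_x$ maps the stabilizer of a letter $x$ onto $G$. It is then level-transitive. A level-transitive self-similar group is \emph{regular branch} if it has a subgroup $K$ of finite index with $K^X\le K$. Passing to the normal core, we may assume that $K$ is normal.

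If the $g$-orbit of a letter $x$ has length $\ell$, the \emph{return} of $g$ at $x$ is
\[
R_x(g)=g^\ell|_x=g|_x\;g|_{x^g}\cdots g|_{x^{g^{\ell-1}}}.
\]
Returns at letters of the same orbit are conjugate. If $fc=cg$, then $R_x(f)\,c|_x=c|_x\,R_{x^c}(g)$. We need the following form of the standard converse.

\begin{lemma}\label{l:conj}
Let $G$ be self-similar, and let $K$ be a normal subgroup with $K^X\le K$. Let $f,g,c\in G$ satisfy $fc\equiv cg\pmod{K^X}$. Suppose that for one letter $x$ in each $f$-orbit on $X$ there is $k_x\in c|_xK$ with $R_x(f)\,k_x=k_x\,R_{x^c}(g)$. Then $fc'=c'g$ for some $c'\in cK^X$.
\end{lemma}

\begin{proof}
Note that $K^X$ is normal in $G$, and that $c$ conjugates the root permutation of $f$ to that of $g$. Give $c'$ the root permutation of $c$. For each chosen letter $x$, with orbit length $\ell$, put
\begin{equation}\label{e:conj}
c'|_{x^{f^i}}=(f^i|_x)^{-1}\,k_x\,(g^i|_{x^c})\qquad(0\le i<\ell).
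\end{equation}
By the hypothesis on $k_x$, the formula also holds for $i=\ell$. Therefore $fc'$ and $c'g$ both have the section $(f^i|_x)^{-1}k_x(g^{i+1}|_{x^c})$ at $x^{f^i}$, and so they are equal. Since $f^ic\equiv cg^i\pmod{K^X}$, the sections of $c$ satisfy \eqref{e:conj} modulo $K$. Hence $c'c^{-1}\in K^X$.
\end{proof}

\section{Conservative machines}\label{s:machines}

Fix $d\ge2$ and let $Y=\{0,\dots,d-1\}$. The \emph{pieces} of an integer $n$ are the numbers $\lfloor(n+j)/d\rfloor$, $j\in Y$. Their sum is $n$.

A \emph{conservative machine} has states $0,\dots,s-1$ and registers indexed by $I=\{0,\dots,r-1\}$, where $r\ge5$. A \emph{configuration} is a pair $(q,v)$, where $q$ is a state and $v\in\Z^I$ satisfies
\[
v_0=1,\qquad \sum_{i\in I}v_i=0 .
\]
We write $v_{ij}=\lfloor(v_i+j)/d\rfloor$. Each state carries one of the following instructions.
\begin{itemize}
\item \textsc{Move}$(\varphi,q')$, where $\varphi\colon I\times Y\to I$ and $\varphi^{-1}(0)=\{0\}\times Y$. Go to $(q',v')$, where $v'_k=\sum_{\varphi(i,j)=k}v_{ij}$.
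\item \textsc{Test}$(k,q',q'')$. Go to $(q',v)$ if $v_k$ is even, and to $(q'',v)$ if it is odd.
\item \textsc{Add}$(q')$. Go to $(q',\,v-\mathbf e_1+\mathbf e_2+\mathbf e_3-\mathbf e_4)$, where the $\mathbf e_i$ are the unit vectors.
\item \textsc{Halt}.
\end{itemize}

\begin{proposition}\label{p:machine}
There are a conservative machine and computable sequences of configurations $(q_0,v^n)$ and $(q_0,w^n)$ with the following properties.
\begin{enumerate}
\item The run from $(q_0,v^n)$ never halts.
\item If $n\in\No$, the run from $(q_0,w^n)$ halts.
\item If $n\in\Yes$, the two runs reach the same configuration at the same time. At each earlier time they are in the same state, and their vectors are congruent modulo $2d^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Besides registers $0,\dots,4$ we use two counters $\mathsf R_1,\mathsf R_2$, a flag $\mathsf F$, a balance $\mathsf B$, a ruler $\mathsf L$, and auxiliary registers $\mathsf C,\mathsf U,\mathsf V$. The ruler always holds a power of $d$ when it is consulted. Each subroutine below finds its scratch registers empty and leaves them empty. In a \textsc{Move}, pieces that are not mentioned stay in their own register. To \emph{merge} one register into another is to move all its pieces there.

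\smallskip
(a) \emph{Adding $\pm1$ to a register $\mathsf W$.} Execute \textsc{Add}. Merge register $2$ (for $+1$) or register $1$ (for $-1$) into $\mathsf W$. Merge the other three of the registers $1,\dots,4$ into $\mathsf B$.

\smallskip
(b) \emph{Testing whether $d$ divides $\mathsf W$.} Move piece $0$ of $\mathsf W$ to register $1$ and piece $d-1$ to register $2$. These pieces are equal if $d\mid\mathsf W$, and differ by $1$ otherwise. Test both parities, remember the answer in the state, and merge both registers back into $\mathsf W$.

\smallskip
(c) \emph{Testing whether $\mathsf L$ divides $\mathsf W$.} Repeat the following. If $d\nmid\mathsf L$, then $\mathsf L=1$; exit with the answer yes. Otherwise, if $d\nmid\mathsf W$, exit with the answer no. Otherwise move the pieces $1,\dots,d-1$ of $\mathsf L$ to $\mathsf U$ and those of $\mathsf W$ to $\mathsf V$. This divides both $\mathsf L$ and $\mathsf W$ by $d$, so the loop terminates with the correct answer. On exit, merge $\mathsf U$ into $\mathsf L$ and $\mathsf V$ into $\mathsf W$. This restores their original values.

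\smallskip
(d) \emph{Multiplying $\mathsf L$ by $d$.} Starting from $\mathsf C=0$, repeatedly add $1$ to $\mathsf C$ and test whether $\mathsf L\mid\mathsf C$, until the answer has been yes $d-1$ times. Now $\mathsf C=(d-1)\mathsf L$. Merge $\mathsf C$ into $\mathsf L$.

\smallskip
A Minsky machine has two nonnegative counters, which it can increment, decrement and test for zero. By \cite[Chapter 14]{Mi} there are a Minsky machine and a computable function $\iota$ such that, started with counters $(\iota(n),0)$, the machine accepts if $n\in\Yes$ and rejects if $n\in\No$.

We simulate it in $\mathsf R_1,\mathsf R_2$, calling (d) before each increment of a counter. If $\mathsf L$ initially exceeds both counters, it continues to do so. A counter is then zero exactly when $\mathsf L$ divides it, so (c) is a zero test. If the Minsky machine accepts, we merge $\mathsf F$ into $\mathsf B$ and enter an endless loop. If it rejects, we test whether $\mathsf L\mid\mathsf F$. If so we enter an endless loop, and if not we halt.

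In both $v^n$ and $w^n$, let $\mathsf R_1=\iota(n)$ and let $\mathsf L$ be the least power of $d$ exceeding $\iota(n)$ and $2d^2$. Let $\mathsf F=0$ in $v^n$ and $\mathsf F=2d^2$ in $w^n$. Register $0$ holds $1$, the balance $\mathsf B$ makes the sum zero, and the other registers are empty. Then (1) and (2) are clear. Until the Minsky machine stops, $\mathsf F$ and $\mathsf B$ are never tested and no piece leaves either of them. So the two runs differ only by $2d^2$ in $\mathsf F$ and $-2d^2$ in $\mathsf B$. Merging $\mathsf F$ into $\mathsf B$ removes this difference, which proves (3).
\end{proof}

\section{The automaton}\label{s:automaton}

Fix a conservative machine with $s$ states and $r$ registers.

\subsection{The alphabet}
Let $z_0$ be a power of $d$ greater than $36rs$, and put $z_k=d^{2k}z_0$ for $k=1,\dots,10$. Put
\[
m=2\log_dz_{10}+4,\qquad M=d^{m-1},\qquad X=\Z/d^m\Z .
\]
We identify $X$ with $Y^m$ by writing numbers in base $d$, least significant digit first. The letter $p+jM$, with $0\le p<M$ and $j\in Y$, is written $(p,j)$. We call $p$ its \emph{site} and $j$ its \emph{sheet}.

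Define permutations of $X$ by $x^\rho=x+1$, $x^\kappa=-x$, and
\[
(12r+2,\,j)^\sigma=(12r+2,\,j+1),\qquad(12r+4,\,j)^\sigma=(12r+4,\,j-1).
\]
Here sheets are taken modulo $d$, and $\sigma$ fixes all other letters. Two more permutations, $\pi$ and $a$, depend on the theorem being proved. For a permutation $\alpha$ write $\hat\alpha=\kappa\alpha\kappa\alpha^{-1}$, and note that $\widehat{\rho^k}=\rho^{-2k}$.

\smallskip
\emph{Version A.} Let $\pi=\rho^2$ if $d$ is even, and $\pi=\rho$ if $d$ is odd. In both cases $\pi=a^2$ for some power $a$ of $\rho$. Then $\hat a=\pi^{-1}$.

\smallskip
\emph{Version B} ($d\ge3$). Let $\pi=\rho$, and let $a$ exchange the values $0$ and $1$ of the first digit. On the first digit, the four factors of $\hat a$ send $0\mapsto0\mapsto1\mapsto-1\mapsto-1$. So $\hat a\pi$ preserves the set of letters with first digit $0$, and is not transitive on $X$.

\smallskip
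Let $W=\langle\rho,\kappa,\sigma,a\rangle$. This finite group preserves congruence modulo each $d^i$, $i\le m$, so it preserves the tree structure of $Y^m$.

\subsection{The element $t$}
Put $\xi=(12r+2,\,d-1)$ and $\eta=\xi^\sigma=(12r+2,\,0)$. Let $t\in\Aut(X^*)$ have root permutation $\sigma$ and sections
\[
t|_\xi=t,\qquad t|_{(p,j)}=\kappa\quad\text{for }p\in\{2,\,4,\,24r+2,\,24r+4\},\ j\in Y,
\]
and trivial sections at the other letters. For $n\in\Z$, the power $t^n$ has root permutation $\sigma^n$. Its sections at the four listed sites are $\kappa^n$, and
\begin{equation}\label{e:power}
t^n|_{(12r+2,\,j)}=t^{\lfloor(n+j)/d\rfloor}.
\end{equation}
Its sections at the other letters are trivial. In particular $t$ has infinite order.

Write $t_p=\rho^{-p}t\rho^p$. This is $t$ with its first letters translated by $p$.

Divide the sites $0,\dots,36rs-1$ into \emph{cells} of $12$ consecutive sites. For a state $q$ and a register $i$ put
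\[
p(q,i)=36rq+12i .
\]
The cells beginning at $p(q,i)$, at $p(q,i)+12r$ and at $p(q,i)+24r$ are the \emph{left}, \emph{middle} and \emph{right} cells of $(q,i)$. Thus each state owns an interval consisting of $r$ left cells, then $r$ middle cells, then $r$ right cells.

The element $t_{q,i}:=t_{p(q,i)}$ acts only on words whose first letter lies at offset $2$ or $4$ in one of the three cells of $(q,i)$. Hence all the $t_{q,i}$ commute.

\subsection{The element $h$}
The element $h$ has trivial root permutation. Its sections at the letters $(z_1,d-1),\dots,(z_{10},d-1)$ are, in this order,
\begin{equation}\label{e:tail}
\rho,\ \rho^{-1},\ \kappa,\ \kappa,\ \sigma,\ \sigma^{-1},\ a,\ a^{-1},\ h,\ \pi .
\end{equation}
Their product is $h\pi$. The first eight are used only in Proposition~\ref{p:branch}. Put $\zeta=(z_9,d-1)$, so that $h|_\zeta=h$.

All other nontrivial sections of $h$ at letters lie at even offsets in the cells. For a given cell and sheet, let $\gamma_0,\dots,\gamma_5$ be the sections at offsets $0,2,\dots,10$. They have the following form.
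\begin{itemize}
\item In a left or right cell, $(\gamma_0,\gamma_1,\gamma_2)=(1,\alpha,\alpha^{-1})$ for some \emph{label} $\alpha\in W$. The label is $1$ unless stated otherwise.
\item In a middle cell, $(\gamma_0,\gamma_1,\gamma_2)=(\rho^{-p},1,\rho^p)$ for some \emph{target} $p\in\Z$.
\item We take $\gamma_3=\gamma_4=\gamma_5=1$, unless we say that $t_pt_{p'}^{-1}$ is \emph{appended}. In that case $(\gamma_3,\gamma_4,\gamma_5)=(\rho^{-p},\,t\rho^{p-p'}t^{-1},\,\rho^{p'})$, whose product is $t_pt_{p'}^{-1}$.
\end{itemize}

The choices in the cells of a state $q$ are determined by its instruction.
\begin{itemize}
\item \textsc{Move}$(\varphi,q')$. On sheet $j$, the middle cell of $(q,i)$ has target $p(q',\varphi(i,j))$.
\item \textsc{Test}$(k,q',q'')$. Put $\delta=18r(q''-q')$. On every sheet, the middle cell of $(q,i)$ has target $p(q',i)$, and the left and right cells of $(q,k)$ have labels $\rho^\delta$ and $\rho^{-\delta}$.
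\item \textsc{Add}$(q')$. On every sheet, the middle cell of $(q,i)$ has target $p(q',i)-24$, and the left and right cells of $(q,0)$ have labels $\rho^{12}$ and $\rho^{-12}$. On sheet $0$, append $b=t_{q',1}t_{q',2}^{-1}$ to the middle cell of $(q,0)$, and append $b^{-1}$ to the right cell of $(q,0)$.
\item \textsc{Halt}. All targets are $0$. On sheet $d-1$, the right cell of $(q,0)$ has label $a$.
\end{itemize}

Every section of $h$ at a letter other than $\zeta$ lies in $W$ or in $t\langle\rho\rangle t^{-1}$. So $h^{|W|}$ has trivial root permutation, is its own section at $\zeta$, and has trivial sections at the other letters. Hence $h^{|W|}=1$.

\subsection{The simulation}
To a configuration $(q,v)$ we associate the element
\[
g(q,v)=\Bigl(\prod_{i\in I}t_{q,i}^{\,v_i}\Bigr)h\pi .
\]
Let $X_0=X$ if $\pi=\rho$, and let $X_0$ be the set of even letters if $\pi=\rho^2$.

\begin{proposition}\label{p:sim}
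The orbit of the letter $0$ under $g(q,v)$ is $X_0$. On $X\setminus X_0$ the element $g(q,v)$ acts as $\pi$, with trivial sections. If the machine goes from $(q,v)$ to $(\tilde q,\tilde v)$ in one step, then
\[
R_0\bigl(g(q,v)\bigr)=g(\tilde q,\tilde v).
\]
If $q$ carries \textsc{Halt}, then $R_0(g(q,v))=\hat a\,h\,\pi$.
\end{proposition}

\begin{proof}
Write $g=g(q,v)=Th\pi$, so that $x^g=x^{T\pi}$ and $g|_x=T|_x\,h|_{x^T}$. Both $T$ and $h$ act only at even sites. If $\pi=\rho^2$, then $M$ is even, and the claim about $X\setminus X_0$ follows.

Follow the orbit of $0$. It advances through the sites in increasing order, in steps of $1$ or $2$. The only letters moved by $T$ lie in the middle cells of $q$. If the orbit enters the middle cell of $(q,i)$ on sheet $j$, it is moved to sheet $j+v_i$ at offset $2$, and back to sheet $j$ at offset $4$. So it leaves each cell on the sheet on which it entered, and after the last site it passes to $(0,j+1)$. It returns to $0$ after $d$ such passes. As $j\mapsto j+v_i$ permutes the sheets, it has then visited each letter of $X_0$ exactly once.

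The return $R_0(g)$ is the product of the sections met on the way. Consider pass $j$ and a cell of $(q_1,i)$. Put $n=v_i$ if $q_1=q$, and $n=0$ otherwise. A left or right cell with label $\alpha$ contributes
\[
\kappa^n\alpha\kappa^n\alpha^{-1}=\begin{cases}1&\text{if $n$ is even,}\\ \hat\alpha&\text{if $n$ is odd.}\end{cases}
\]
By \eqref{e:power}, and because $\gamma_1=1$ on all its sheets, a middle cell with target $p$ contributes
\[
\rho^{-p}\,t^{\lfloor(n+j)/d\rfloor}\rho^p=t_p^{\lfloor(n+j)/d\rfloor}.
\]
In either case the appended element, if any, comes next.

For $q_1\ne q$ all these contributions are trivial, except possibly for an appended $b$ followed by $b^{-1}$, which cancel. Therefore, by \eqref{e:tail},
\[
R_0(g)=P_0P_1\cdots P_{d-1}\,h\pi ,
\]
where $P_j$ is the contribution of the cells of $q$ in pass $j$. We compute it for each instruction.

\textsc{Move}. Here $P_j=\prod_it_{q',\varphi(i,j)}^{\,v_{ij}}$, as required.

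\textsc{Test}. If $v_k$ is even, then $P_j=\prod_it_{q',i}^{\,v_{ij}}$. If $v_k$ is odd, then
\[
P_j=\rho^{-2\delta}\Bigl(\prod_it_{q',i}^{\,v_{ij}}\Bigr)\rho^{2\delta}=\prod_it_{q'',i}^{\,v_{ij}} .
\]
Since $\sum_jv_{ij}=v_i$, the product over $j$ is as required in both cases.

\textsc{Add}. As $v_0=1$, the contribution of the middle cells is conjugated by $\rho^{24}$. So $P_j=\prod_it_{q',i}^{\,v_{ij}}$ for $j\neq0$, and $P_0$ has the additional factor
\[
(\rho^{-24}b\rho^{24})\,b^{-1}=t_{q',3}\,t_{q',4}^{-1}\,t_{q',2}\,t_{q',1}^{-1}.
\]

\textsc{Halt}. As $v_0=1$ and $\sum v_i=0$, we get $P_0\cdots P_{d-1}=t^{\sum v_i}\,\hat a=\hat a$.
\end{proof}

\begin{corollary}\label{c:sim}
In Version A, $g(q,v)$ has finite order if and only if the run from $(q,v)$ halts. In Version B, $g(q,v)$ is level-transitive if and only if this run does not halt.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:sim}, the order of $g(q,v)$ is $|X_0|$ times the order of its return at $0$. An infinite run therefore gives infinite order. In Version A a halting run ends with the return $\pi^{-1}h\pi$, which has finite order.

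For any $g$, the length of the orbit of the word $0^n$ is the product of the lengths of the orbits of $0$ under $g,R_0(g),\dots,R_0^{n-1}(g)$. In Version B all these lengths equal $|X|$ along an infinite run. A halting run produces the return $\hat ah\pi$, whose root permutation $\hat a\pi$ is not transitive.
\end{proof}

\section{The structure of the groups}

Everything in this section holds in both versions. Put
\[
S=\langle h\rangle\ \cup\ t\langle\rho\rangle t^{-1}\ \cup\ Wt^{\pm1}W\ \cup\ W,\qquad H=\langle S\rangle=\langle\rho,\kappa,\sigma,a,t,h\rangle .
\]
The set $S$ is finite and closed under inversion. The sections of its elements at letters are as follows.
\begin{itemize}
\item The element $h^k$ has the section $h^k$ at $\zeta$. Its other sections lie in $t\langle\rho\rangle t^{-1}\cup W$.
\item The sections of $t\rho^kt^{-1}$ lie in $\{1,\kappa,t\}\{1,\kappa,t^{-1}\}\subseteq Wt^{\pm1}W\cup W$.
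\item The sections of elements of $Wt^{\pm1}W$ lie in $\{1,\kappa,t^{\pm1}\}$.
\item We have $t|_\xi=t$ and $t^{-1}|_\eta=t^{-1}$. The other sections of $t^{\pm1}$ lie in $\{1,\kappa\}$.
\item The sections of elements of $W$ are trivial.
\end{itemize}
So $S$ is an automaton over $X$, and $H$ is an automaton group.

All root permutations of elements of $S$ lie in $W$. Hence the identification $X=Y^m$ also makes $H$ a group of automorphisms of $Y^*$. Let $\mathcal A$ be the set of sections of elements of $S$ at words over $Y$. Every element of $\mathcal A$ has the form $y|_w$ with $y\in S$ and $|w|<m$. So $\mathcal A$ is finite, self-similar and closed under inversion. Put
\[
G=\langle\mathcal A\rangle\le\Aut(Y^*).
\]
This is an automaton group on $d$ letters, and it contains $H$.

\begin{proposition}\label{p:contr}
The groups $G\le\Aut(Y^*)$ and $H\le\Aut(X^*)$ are contracting and lie in $\Pol(1)$.
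\end{proposition}

\begin{proof}
Call the following transitions of $S$, labelled by input and output, \emph{loops}:
\[
h^k\xrightarrow{\ \zeta|\zeta\ }h^k,\qquad t\xrightarrow{\ \xi|\eta\ }t,\qquad t^{-1}\xrightarrow{\ \eta|\xi\ }t^{-1}.
\]
By the list above, a path in $S$ that avoids the identity has four consecutive parts, each possibly empty: repetitions of a loop at some $h^k$; at most three transitions; repetitions of a loop at $t$ or $t^{-1}$; at most one transition. There are $O(n)$ such paths of length $n$. So $S$ has at most linear activity over $X$, and hence $\mathcal A$ has at most linear activity over $Y$.

Next we check that the $3m$ cyclic shifts of the words $\xi,\eta,\zeta\in Y^m$ are pairwise distinct. Number the digits from $0$. Let $k_0$ be the position of the highest nonzero digit of $12r+2$, and let $k_1=\log_dz_9>k_0$. Each of the three words is nonzero and has exactly one maximal cyclic run of zeros longer than $m/2$. This run has length $m-2-k_1$ in $\zeta$, length $m-2-k_0$ in $\xi$, and length at least $m-1-k_0$ in $\eta$. Its length thus determines the word, and its position determines the shift.

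We claim that
\begin{equation}\label{e:nucleus}
(yy')|_u\in\mathcal A\qquad\text{for all }y,y'\in\mathcal A\text{ and }u\in Y^*\text{ with }|u|\ge50m .
\end{equation}
We have $(yy')|_u=y|_u\,y'|_{u^y}$, so we may assume that both factors are nontrivial. Write $y=y_0|_w$ with $y_0\in S$ and $|w|<m$, and cut $wu$ into blocks of length $m$. The complete blocks label a path in $S$ that avoids the identity. So at most five blocks are incomplete or fail to be loops. The same holds for $y'$ reading $u^y$, possibly with different block boundaries.

Deleting the positions in these ten exceptional blocks leaves at least $40m$ positions of $u$, forming at most eleven intervals. One of the intervals has length at least $3m$, and so contains a whole block of the first path. The output of this block is one of $\xi,\eta,\zeta$. The second path reads this output while repeating a single loop, so it is also a cyclic shift of the input of that loop. By the previous paragraph, the blocks of the two paths are aligned, and the output of the first loop equals the input of the second. At the beginning of this block the pair of states is therefore $(h^k,h^l)$, $(t,t^{-1})$ or $(t^{-1},t)$. Their product lies in $\langle h\rangle\subseteq\mathcal A$. As $(yy')|_u$ is a section of this product, \eqref{e:nucleus} follows.

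By \eqref{e:nucleus}, the sections at depth $50m$ of a product of $n\ge2$ elements of $\mathcal A$ are products of $n-1$ elements of $\mathcal A$. So all sufficiently deep sections of an element of $G$ lie in $\mathcal A$. Likewise, all sufficiently deep sections over $X$ of an element of $H$ lie in $\mathcal A\cap H$.
\end{proof}

\begin{proposition}\label{p:branch}
The group $H\le\Aut(X^*)$ is self-replicating. The subgroup $K=[H,H]\langle t^{2d}\rangle$ is normal of finite index and satisfies $K^X\le K$. Moreover $t^{2d^2}\in K^X$.
\end{proposition}

\begin{proof}
For each of the six generators $y$ we choose $\tilde y\in H$ fixing all letters, and a letter $x_y$, such that $\tilde y|_{x_y}=y$. For $y=t$ take $\tilde t=t\sigma^{-1}$ and $x_t=\xi$. For $y=\rho,\kappa,\sigma,a,h$ take $\tilde y=h$ and $x_y=(z_k,d-1)$, with $k=1,3,5,7,9$ respectively. Put $y^*=\rho^{x_y}\tilde y\rho^{-x_y}$, so that $y^*|_x=\tilde y|_{x+x_y}$. The elements $y^*$ fix all letters, and their sections at $0$ generate $H$. Since $\rho$ is transitive on $X$, the group $H$ is self-replicating.

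Let $y,y'$ be two different members of the list of generators. We claim that $0$ is the only letter at which both $y^*$ and $y'^*$ have nontrivial sections. Suppose that $\tilde y|_x\ne1$, $\tilde y'|_{x'}\ne1$ and $x-x_y=x'-x_{y'}$. The sites $p,p',p_y,p_{y'}$ of these four letters lie in $[0,z_0)\cup\{z_1,\dots,z_{10}\}$. Since $M>2z_{10}$, we have $p-p'=p_y-p_{y'}$ as integers.

We may assume that $p_y>p_{y'}$. Then $p_y=z_k$ for some $k\ge1$, and $p_{y'}\le z_k/4$. Hence $3z_k/4\le p-p'\le z_k$. If $p<z_k$, then $p\le z_k/4$, which is too small. If $p>z_k$, then $p'\le p/4$, so $p-p'\ge3z_k$, which is too large. So $p=z_k$. At this site $h$ has a nontrivial section only on sheet $d-1$, so $x=x_y$. This proves the claim.

It follows that $[y^*,y'^*]=0*[y,y']$. The commutators $[y,y']$ normally generate $[H,H]$, so conjugation by products of the elements $y^*$ and their inverses gives $0*[H,H]\le[H,H]$.

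The element $\tilde t$ has the same sections at letters as $t$, and $\kappa^2=1$. Hence $\tilde t^{\,2}=\xi*t^2$. By \eqref{e:power},
\begin{equation}\label{e:t2d}
t^{2d}=\prod_{j\in Y}(12r+2,\,j)*t^2 .
\end{equation}
Each factor, and also $0*t^2$, is a conjugate of $\tilde t^{\,2}$ by a power of $\rho$. So $0*t^{2d}$ lies in $H$ and is congruent to $t^{2d}$ modulo $[H,H]$. Thus $0*K\le K$. The subgroup $K$ is normal because it contains $[H,H]$, and conjugation by powers of $\rho$ gives $K^X\le K$. The index of $K$ is finite because all generators other than $t$ have finite order. Finally, the $d$th power of \eqref{e:t2d} lies in $K^X$.
\end{proof}

\section{Proofs of the undecidability results}

We apply the construction to the machine of Proposition~\ref{p:machine}, and put
\[
f_n=g(q_0,v^n),\qquad g_n=g(q_0,w^n).
\]
These are computable words in the generators of $H$.

\begin{proof}[Proof of Theorem~\ref{A}]
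Use Version A. By Corollary~\ref{c:sim}, every $f_n$ has infinite order, and $g_n$ has finite order if $n\in\No$.

Let $n\in\Yes$. Let $f^{(i)}$ and $g^{(i)}$ be the elements associated with the two runs at time $i$, and let $N$ be a time at which the runs meet. We show by descending induction on $i\le N$ that $f^{(i)}$ and $g^{(i)}$ are conjugate by an element of $K$. For $i=N$ they are equal.

Let $i<N$. The two configurations have the same state, and their vectors are congruent modulo $2d^2$. Since $t^{2d^2}$ lies in the normal subgroup $K^X$ of $H$, we get $f^{(i)}\equiv g^{(i)}\pmod{K^X}$. By Proposition~\ref{p:sim}, the returns at $0$ are $f^{(i+1)}$ and $g^{(i+1)}$, which are conjugate by an element of $K$. The returns at letters outside $X_0$ are trivial. Lemma~\ref{l:conj}, with $c=1$, gives a conjugator in $K^X\le K$. This completes the induction, so $f_n$ and $g_n$ are conjugate in $H\le G$.

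Now let $\Gamma$ be any group containing $H$. The set
\begin{equation}\label{e:sep}
\{n: f_n\text{ and }g_n\text{ are conjugate in }\Gamma\}
\end{equation}
contains $\Yes$. It misses $\No$, because conjugate elements have the same order. Hence it is not recursive. For the same reason the set of $n$ for which $g_n$ has infinite order is not recursive.

By Propositions~\ref{p:contr} and~\ref{p:branch}, the group $G$ on $d$ letters and the group $H$ on $d^m$ letters have all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Use Version B. An element of $H$ is level-transitive on $Y^*$ if and only if it is level-transitive on $X^*$. By Corollary~\ref{c:sim} and Proposition~\ref{p:machine}, $g_n$ is level-transitive for $n\in\Yes$ and is not for $n\in\No$. Proposition~\ref{p:contr} gives the stated properties of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
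Part (1) holds because the set \eqref{e:sep} is not recursive.

For (2) and (3), use Version A and add two letters $\flat,\sharp$ to $X$. Let every state of $S$ fix the new letters, with trivial sections there. This gives a contracting self-similar copy of $H$ in $\Pol(1)$, which acts trivially on all words beginning with a new letter.

(2) The group $H_n=\langle H,\,\flat*g_n\rangle\cong H\times\langle g_n\rangle$ is generated by an automaton of linear activity that can be computed from $n$. It is contracting, because all sections of its elements at letters lie in $H$. The centre of $H$ is trivial: an element that moves a vertex $u\in X^*$ does not commute with $u*k$ for $1\neq k\in K$. So the centre of $H_n$ is isomorphic to $\langle g_n\rangle$. Therefore $H_n$ is isomorphic to the fixed group $\langle H,\flat*t\rangle\cong H\times\Z$ if and only if $g_n$ has infinite order.

(3) Let $y_n$ fix all letters, with $y_n|_\sharp=y_n$, $y_n|_\flat=g_n$, and trivial sections at the letters of $X$. Then $y_n\in\Pol(2)$, and $y_n$ has the same order as $g_n$. The group $\langle H,y_n\rangle=H\times\langle y_n\rangle$ is generated by an automaton that can be computed from $n$. Every power of $y_n$ is its own section at all the words $\sharp^k$, so the group is not contracting if $g_n$ has infinite order. If $g_n$ has finite order, then $\langle y_n\rangle$ has only finitely many sections. Every section at a letter of an element of $H\times\langle y_n\rangle$ is a section of an element of one of the two factors, so the group is then contracting.
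\end{proof}

\section{The solvable side}

The \emph{orbit-signalizer} of $g$ is the smallest set that contains $g$ and is closed under all the operations $R_x$. It is finite if $g\in\Pol(0)$ \cite{BBSZ}. It is also finite if $g$ is finite-state of finite order, since it consists of sections of powers of $g$. Automaton groups in $\Pol(0)$ are contracting \cite{BN}. So Theorem~\ref{D} follows from the next proposition.

\begin{proposition}
Let $G\le\Aut(X^*)$ be a contracting automaton group with a normal subgroup $K$ such that $K^X\le K$ and $Q=G/K$ is virtually polycyclic. There is an algorithm that decides whether two given elements with finite orbit-signalizers are conjugate in $G$.
\end{proposition}

\begin{proof}
We use the following facts about a virtually polycyclic group. Ascending chains of subgroups stabilize. Membership in a subgroup given by generators is decidable, and generators of the intersection of two such subgroups are computable \cite{BCRS}. The product of two subgroups is closed in the profinite topology \cite{LW}, so membership in it is decidable, by enumerating its elements and the finite quotients in parallel. Consequently one can compute the intersection of two cosets.

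Let $P=Q^X\rtimes\Sym(X)$, a virtually polycyclic group. Reducing sections modulo $K$ gives a homomorphism $c\mapsto\bar c$ from $G$ to $P$, with kernel $K^X$. Since $K^X\le K$, there is a homomorphism $\theta\colon\bar G\to Q$ with $\theta(\bar c)=cK$. It can be evaluated by searching for a word that represents its argument.

Let $\Omega$ be the union of the orbit-signalizers of the two given elements. It is finite, and it is computable because the word problem is solvable. For $f,g\in\Omega$ put
\[
C(f,g)=\{cK: c\in G,\ fc=cg\}\subseteq Q .
\]
It suffices to compute these sets.

Call a family of subsets $E(f,g)\subseteq C(f,g)$ a \emph{system} if, for all $f,g,g'\in\Omega$,
\[
1\in E(f,f),\qquad E(f,g)^{-1}=E(g,f),\qquad E(f,g)E(g,g')\subseteq E(f,g').
\]
Then $E(f,f)$ is a subgroup, and each $E(f,g)$ is empty or a coset of it. So a system is given by finite data, equality of systems is decidable, and ascending chains of systems stabilize. The system generated by finitely many elements of the sets $C(f,g)$ is computable: regard them as labelled edges of a graph on $\Omega$, and read off generators and coset representatives from a spanning forest.

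Choose representatives of the $f$-orbits on $X$ for each $f\in\Omega$. For a system $E$, let $D_E(f,g)$ be the set of $p\in P$ such that $\bar fp=p\bar g$ and
\[
p|_x\in E\bigl(R_x(f),R_{x^p}(g)\bigr)\quad\text{for each representative }x .
\]
Fix a root permutation for $p$ that conjugates that of $f$ to that of $g$. The coordinates $p|_x$ at the representatives may then be chosen freely in the indicated sets, because $E\subseteq C$. The other coordinates are determined by formula \eqref{e:conj}, read in $Q$. The resulting set is empty or is a coset of a subgroup of $P$ with computable generators. Hence
\[
\theta\bigl(D_E(f,g)\cap\bar G\bigr)
\]
is a computable finite union of cosets in $Q$. By Lemma~\ref{l:conj} it is contained in $C(f,g)$. Let $E^+$ be the system generated by $E$ and all these sets. It is computable from $E$.

Let $\mathcal N$ be a finite set as in the definition of contraction. Let $E_0$ be the system generated by the elements $cK\in C(f,g)$ with $c\in\mathcal N$ and $fc=cg$, and put $E_{n+1}=E_n^+$. We compute these systems until $E_{n+1}=E_n$. This must happen, and from then on the sequence is constant.

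It remains to show that the final system is $C$. We claim that if $fc=cg$ and all sections of $c$ at level $n$ lie in $\mathcal N$, then $cK\in E_n(f,g)$. For $n=0$ this is the definition. For $n>0$, each $c|_x$ conjugates $R_x(f)$ to $R_{x^c}(g)$. By induction $\bar c\in D_{E_{n-1}}(f,g)$, and so $cK\in E_n(f,g)$. Since $G$ is contracting, the claim applies to every conjugator for some $n$.
\end{proof}

\end{document}
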